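\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[shortlabels]{enumitem}
\setlist{leftmargin=*}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{sample}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CA}{\mathcal A}
\newcommand{\CG}{\mathcal G}
\newcommand{\CH}{\mathcal H}
\newcommand{\CJ}{\mathcal J}
\newcommand{\CO}{\mathcal O}
\newcommand{\fR}{\mathfrak R}
\newcommand{\Rom}{\RR_{\mathrm{om}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\SL}{\operatorname{SL}}
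\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Lie}{\operatorname{Lie}}

\title{O-minimal flows on homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a real linear algebraic group and let $X\subseteq G$ be definable in an o-minimal expansion of the real field. For unipotent $G$, Peterzil and Starchenko described the closure of the image of $X$ in a nilmanifold by finitely many families of cosets that do not depend on the lattice.

We determine exactly the definable sets for which such a description holds in all finite volume homogeneous spaces on which $G$ acts. They include all definable subsets of unipotent subgroups, and more generally all non-contracting sets, in any dimension and any o-minimal structure. We also characterize the definable curves that equidistribute in all these spaces, and show that every non-contracting curve does so after a definable change of parameter.
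\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a real algebraic subgroup of $\SL(n,\RR)$. By a \emph{representation} of $G$ we mean a homomorphism $G\to\GL(V)$, with $V$ real and finite dimensional, which is polynomial in the matrix entries. A \emph{homogeneous $G$-space} is a quotient $M=\CG/\Gamma$ of a Lie group by a lattice, on which $G$ acts through a continuous homomorphism $\rho:G\to\CG$ such that $\Ad\circ\rho$ is a representation. The quotients of $G$ by its own lattices are examples. If $G$ is unipotent, then any $\rho$ with $\Ad$-unipotent image is allowed. Finite products of homogeneous $G$-spaces are homogeneous $G$-spaces.

We fix an o-minimal expansion $\Rom$ of the real field and study the following question:

\medskip
\emph{For which $\Rom$-definable sets $X\subseteq G$ can the closure of $Xx$, for $x$ in a homogeneous $G$-space, be described by finitely many families of homogeneous sets, and what are these families?}
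\medskip

Peterzil and Starchenko \cite[Theorem 1.3]{PS}, continuing their work on tori \cite{PS0}, gave such a description for every definable $X$ when $G$ is unipotent and $M=G/\Gamma$ is a nilmanifold. Their proof uses induction through the center of $G$. Beyond nilmanifolds, Shah \cite{Sh94} treated images of polynomial maps, and Bersudsky, Shah and Xing \cite{BSX} treated non-contracting curves definable in a polynomially bounded structure. As far as we know, the question has remained open for sets of higher dimension, even for semialgebraic subsets of a unipotent subgroup of $\SL(n,\RR)$, and for curves in structures such as $\RR_{\exp}$.

Call a subgroup of $G$ a \emph{u-subgroup} if it is generated by unipotent one-parameter subgroups. The trivial group is included. The homogeneous sets in our question are those provided by Ratner's theorem.

\begin{thm}[\cite{R2}]\label{ratner}
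Let $H\subseteq G$ be a u-subgroup and $x$ a point of a homogeneous $G$-space $\CG/\Gamma$. Then $\cl(Hx)$ is the orbit of a closed connected subgroup of $\CG$ containing $\rho(H)$, and carries a probability measure $\mu_{H,x}$ invariant under that subgroup.
\end{thm}

A \emph{definable curve on $X$} is a continuous definable map $\gamma:[0,\infty)\to X$. It is \emph{near} a coset $gH$ if $\gamma(t)H\to gH$ in $G/H$ as $t\to\infty$. Following \cite{BSX}, it is \emph{non-contracting} if $\gamma(t)v\not\to0$ for every nonzero vector $v$ in every representation of $G$. In that case, among the left cosets of u-subgroups that $\gamma$ is near there is a smallest one, the \emph{nearest coset} $A_\gamma$ (see Section~\ref{sec-nearest}). For a bounded curve it is the limit point.

\begin{defn}
For definable $X\subseteq G$, let $\CA(X)$ be the family of the cosets $A_\gamma$, where $\gamma$ ranges over the non-contracting definable curves on $X$. We say that $X$ is \emph{unipotent at infinity} if every definable curve on $X$ is near some member of $\CA(X)$.
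\end{defn}

This condition involves no lattice. Our main theorem shows that it answers the question.

\begin{thm}\label{main}
Let $X\subseteq G$ be $\Rom$-definable. There are nontrivial u-subgroups $L_1,\dots,L_m$ and closed definable sets $C_1,\dots,C_m\subseteq G$, with $\dim C_i<\dim X$, such that the following are equivalent.
\begin{enumerate}[(a)]
\item $X$ is unipotent at infinity.
\item For every point $x$ of every homogeneous $G$-space,
\begin{equation}\label{formula}
\cl(Xx)=\cl(X)x\cup\bigcup_{i=1}^m C_i\cl(L_ix).
\end{equation}
\item There are u-subgroups $K_1,\dots,K_r$ and sets $E_1,\dots,E_r\subseteq G$ such that $\cl(Xx)=\bigcup_jE_j\cl(K_jx)$ for every point $x$ of every homogeneous $G$-space.
\end{enumerate}
When these hold, $C_i$ is compact whenever $L_i$ is maximal among $L_1,\dots,L_m$. Whether or not they hold, the inclusion $\supseteq$ in \eqref{formula} is valid, and $\cl(X)\cup\bigcup_iC_iL_i$ is exactly the set of $g\in G$ such that $gx\in\cl(Xx)$ for all such $x$.
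\end{thm}

For a lattice $\Gamma\subseteq G$, with quotient map $\pi:G\to G/\Gamma$, write $\cl(\pi(L))=\pi(L^\Gamma)$ as in Theorem~\ref{ratner}. Condition (a) is automatic when no curve on $X$ contracts a vector, so we obtain:

\begin{cor}\label{cor1}
Suppose that $X\subseteq G$ is definable and $0\notin\cl(Xv)$ for every nonzero vector $v$ in every representation of $G$. This is the case if $X$ lies in a unipotent subgroup. Then \eqref{formula} holds. In particular, for every lattice $\Gamma\subseteq G$,
\[\cl(\pi(X))=\pi\Bigl(\cl(X)\cup\bigcup_{i=1}^mC_iL_i^\Gamma\Bigr).\]
\end{cor}

For unipotent $G$ the last formula is the theorem of Peterzil and Starchenko. We also get a criterion for density.

\begin{cor}\label{cor2}
Suppose that $G$ is generated by unipotent one-parameter subgroups, and let $X\subseteq G$ be definable. Then $\cl(Xx)=\cl(Gx)$ for every point $x$ of every homogeneous $G$-space if and only if there is a definable curve $\gamma$ on $X$ such that $\|\gamma(t)v\|\to\infty$ for every vector $v$, in any representation, that is not fixed by $G$.
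\end{cor}

The dynamical part of the proof is an equidistribution theorem. Say that a definable curve $\gamma$ is \emph{uniformly non-contracting} if for every representation $V$ there are $c,T_0>0$ such that
\begin{equation}\label{unc}
\max_{T\le t\le2T}\|\gamma(t)v\|\ge c\|v\|\qquad(v\in V,\ T\ge T_0).
\end{equation}

\begin{thm}\label{equi}
Let $\gamma$ be a definable curve on $G$.
\begin{enumerate}
\item The measures $\frac1T\int_0^T\delta_{\gamma(t)x}\,dt$ converge to a probability measure for every point $x$ of every homogeneous $G$-space if and only if $\gamma$ is uniformly non-contracting. The limit is then $g\mu_{H,x}$, where $A_\gamma=gH$.
\item If $\gamma$ is non-contracting, then $\gamma\circ\theta$ is uniformly non-contracting for some definable homeomorphism $\theta$ of $[0,\infty)$. If $\Rom$ is polynomially bounded, one can take $\theta(t)=t$.
\end{enumerate}
\end{thm}

For polynomially bounded $\Rom$, the equidistribution of non-contracting curves is \cite[Theorem 1.7]{BSX}, which extends \cite[Theorem 1.6]{PS}. Both papers note that it fails for $\log t$ modulo $1$. Theorem~\ref{equi} shows that such a failure is always due to the parametrization. Weights from a Hardy field play a similar role in Richter's work \cite{Ri} on sequences in nilmanifolds.

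\begin{rem}
\begin{enumerate}
\item A set may contain contracting curves and still be unipotent at infinity. Images of polynomial maps always are (Lemma~\ref{poly}), so \eqref{formula} includes the topological part of Shah's theorem. Another example is the set of matrices
$\left(\begin{smallmatrix}t&ts\\0&1/t\end{smallmatrix}\right)$ with $t\ge1$ and $0\le s\le1$. The curve $s=0$ is contracting, while the nearest coset of the curve $s=t^{-1/2}$ is all of $\SL(2,\RR)$.
\item A ray in a diagonal subgroup is not unipotent at infinity. The orbit closures of such rays can be fractal.
\item The necessity of (a) concerns descriptions that are valid in all homogeneous $G$-spaces. We make no claim about one particular lattice when (a) fails.
\end{enumerate}
\end{rem}

\subsection{On the proof}
The proof has three parts.

We first treat curves, by Ratner's theorems, the non-divergence scheme of Kleinbock and Margulis \cite{KM}, and the linearization of Dani and Margulis \cite{DM}, organized as in \cite{Sh94,MS,BSX}. These methods usually require the functions $\|\gamma(t)v\|$ to be $(C,\alpha)$-good, which already fails for $e^t$. We prove instead a one-sided estimate (Proposition~\ref{onesided}), valid in every o-minimal structure. It compares a function with its value at the \emph{left endpoint} of an interval, and is similar in spirit to the Remez inequality for M\"untz polynomials \cite{BE}. A covering lemma shows that this is enough.

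Next we reduce $\CA(X)$ to cosets of finitely many groups. Here we use the tame pairs and neat families of \cite{PS}. In place of the Baire category argument of that paper, we show that the enlarged cosets again belong to $\CA(X)$.

Finally, for the converse, we detect cosets of u-subgroups in spaces of affine lattices and in congruence quotients.

\section{Preliminaries}

\subsection{Subgroups and representations}
All vector spaces carry Euclidean norms. We write $\bar H$ for the Zariski closure of $H$ in $\SL(n,\RR)$. Representations and homogeneous spaces of a u-subgroup are defined in the same way as for $G$.

\begin{fact}\label{ugroups}
Let $H\subseteq G$ be a u-subgroup.
\begin{enumerate}
\item $H$ is the identity component of $\bar H$. We have $H=S\ltimes U$ and $\bar H=\bar S\ltimes U$, where $U$ is unipotent and $S$ is connected semisimple without compact factors. Conversely, every such product $S\ltimes U$ is a u-subgroup.
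\item $\bar H$ is the stabilizer of a vector $v_H$ in a representation of $\SL(n,\RR)$.
\item The u-subgroups of $G$ form a semialgebraic family.
\end{enumerate}
\end{fact}

For (1) see \cite[Lemma 2.9]{Sh91}. Part (2) is Chevalley's theorem, as $H$ has no nontrivial polynomial character. Part (3) follows from (1): there are finitely many possible $S$ up to conjugacy, and $U$ is the exponential of a Lie algebra of nilpotent matrices normalized by $S$.

The orbit $Gv_H$ is locally closed, hence homeomorphic to $G/\bar H$, and $G/H\to G/\bar H$ is a finite covering. So a curve $\gamma$ with $\gamma(t)v_H\to gv_H$, $g\in G$, is near some coset of $H$ contained in $g\bar H$.

The polynomial characters of $G$ form a finitely generated group. Adding generators and their inverses as diagonal entries, we re-embed $G$ so that every character occurs in a tensor power of $\RR^n$, and $n\ge2$. This changes none of our statements, and we assume it from now on. The next lemma is standard (see \cite{BHM}).

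\begin{lem}\label{extend}
Every representation of $G$, or of a u-subgroup, embeds in the restriction of a representation of $\SL(n,\RR)$.
\end{lem}
\begin{proof}
Using matrix coefficients, write the representation as $V=V_2/V_1$, where $V_1\subseteq V_2$ are invariant subspaces of a representation of $\SL(n,\RR)$. With $k=\dim V_1$, the product $V\otimes\bigwedge^kV_1$ embeds in $\bigwedge^{k+1}V_2$. For a u-subgroup the character $\bigwedge^kV_1$ is trivial. For $G$, tensor with its inverse.
\end{proof}

\subsection{Lattices}
Let $\CG$ be a connected Lie group and $\Gamma$ a lattice in it. The group $\CG$ acts on $\bigwedge\Lie(\CG)$ through $\Ad$. For a nontrivial connected Lie subgroup $F$, let $p_F$ be the wedge of a basis of $\Lie(F)$.

\begin{fact}\label{singular}
Let $W$ be a nontrivial $\Ad$-unipotent one-parameter subgroup of $\CG$.
\begin{enumerate}
\item For $g\in\CG$ there is a smallest closed connected subgroup $F(g)\supseteq g^{-1}Wg$ with $F(g)\Gamma$ closed. The group $F(g)\cap\Gamma$ is a lattice in $F(g)$, and the $W$-orbit of $g\Gamma$ is equidistributed for the translate by $g$ of the $F(g)$-invariant probability measure on $F(g)\Gamma/\Gamma$ \cite{R2}.
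\item Only countably many groups $F$ occur as $F(g)$ \cite[Theorem 1.1]{R1}. For each of them $\Gamma p_F$ is closed and discrete \cite[Theorem 3.4]{DM}.
\end{enumerate}
\end{fact}

We also need the usual description of the cusps of $\CG/\Gamma$. It combines passage to the largest semisimple quotient without compact factors (see \cite{BQ}), Margulis' arithmeticity theorem \cite{Ma}, and reduction theory in rank one \cite{GR} (see \cite{Da}).

\begin{fact}\label{cusps}
There are finitely many quotient groups $\CG_i$ of $\CG$, with lattices $\Gamma_i$ containing the images of $\Gamma$, such that $\CG/\Gamma\to\prod_i\CG_i/\Gamma_i$ is proper and, for each $i$, one of the following holds.
\begin{itemize}
\item[(A)] $\Gamma_i$ preserves a lattice $\Lambda\subseteq\Lie(\CG_i)$ of covolume $1$, and $g\Gamma_i\mapsto g\Lambda$ is a proper map to the space of unimodular lattices.
\item[(R)] There are $r_0>0$ and a $\Gamma_i$-invariant closed discrete set $\Sigma\subseteq\bigwedge\Lie(\CG_i)$, not containing $0$, with two properties. For each $g$, at most one $v\in\Sigma$, up to sign, has $\|gv\|<r_0$. For each $\delta>0$, the set of $g\Gamma_i$ with $\|gv\|\ge\delta$ for all $v\in\Sigma$ is compact.
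\end{itemize}
\end{fact}

\subsection{Model theoretic preliminaries}
We refer to \cite{vdD} for o-minimality. Definable means $\Rom$-definable, and the language has a constant for each real number.

The germs at $+\infty$ of definable functions form a Hardy field $\CH$, which is an elementary extension of $\Rom$. Thus a germ is eventually monotone and $C^1$, and its derivative is in $\CH$. We write $f\prec g$ if $f/g\to0$. If $f\prec t$ then $f'\to0$. Every finite dimensional subspace of $\CH$ has a basis $f_0\prec\dots\prec f_d$ of positive germs.

Let $\fR$ be a sufficiently saturated elementary extension of $\Rom$. In either $\CH$ or $\fR$, we write $X^\sharp$ for the realization of a definable set $X$. We let $\CO\subseteq G^\sharp$ be the group of matrices with finite entries, and $\mu\subseteq\CO$ the group of those infinitesimally close to the identity. The points of $X^\sharp$ in $\CH$ are the germs of definable curves on $X$.

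\begin{fact}[\cite{DL}, {\cite[Section 8]{vdD2}}]\label{pairs}
The pairs $(\CH,\RR)$ and $(\fR,\RR)$, with a predicate for $\RR$, are elementarily equivalent. Every subset of $\RR^k$ definable in one of these pairs is definable in $\Rom$.
\end{fact}

\section{The nearest coset of a curve}\label{sec-nearest}

We use two algebraic results of Bersudsky, Shah and Xing. They hold in every o-minimal structure, and the first rests on Kempf's theory of instability.

\begin{fact}[{\cite[Proposition 1.6 and Theorem 2.5]{BSX}}]\label{hull}
Let $\gamma$ be a definable curve on $G$.
\begin{enumerate}
\item $\gamma$ is non-contracting if and only if $\gamma(t)v\not\to0$ for all nonzero $v\in\bigwedge\RR^n$.
\item If $\gamma$ is non-contracting, then there are a u-subgroup $H_\gamma\subseteq G$, a definable curve $h$ on $H_\gamma$, and $g\in G$, such that $\gamma(t)h(t)^{-1}\to g$ and $\|\gamma(t)v\|\to\infty$ for every vector $v$, in any representation of $G$, that is not fixed by $H_\gamma$.
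\end{enumerate}
\end{fact}

Part (1) is stated in \cite{BSX} for $\SL(n,\RR)$, and applies to $G$ by Lemma~\ref{extend}. We put $A_\gamma=gH_\gamma$. The next lemma shows that this is the nearest coset of the introduction.

\begin{lem}\label{smallest}
Let $\gamma$ be non-contracting and let $L$ be a u-subgroup. If $\gamma$ is bounded in $G/L$, then $H_\gamma\subseteq L$. If $\gamma$ is near $cL$, then $A_\gamma\subseteq cL$.
\end{lem}
\begin{proof}
The curve $\gamma(t)v_L$ is bounded, so the connected group $H_\gamma$ fixes $v_L$ and lies in $L$. It follows that $\gamma(t)L\to gL$.
\end{proof}

\begin{prop}\label{criterion}
Let $X\subseteq G$ be definable. Then $\CA(X)$ is a definable family. A coset $gH$ of a u-subgroup belongs to $\CA(X)$ if and only if the following holds.
\begin{itemize}
\item[$(*)$] For every neighborhood $U$ of $g$, every $R>0$, and all vectors $v_1,\dots,v_k$ in representations of $G$, none fixed by $H$, there is $a\in X\cap UH$ with $\|av_j\|>R$ for all $j$.
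\end{itemize}
\end{prop}
\begin{proof}
Consider the following conditions on $\alpha\in X^\sharp$:
\begin{enumerate}[(i)]
\item $\alpha v$ is not infinitesimal for any nonzero real $v\in\bigwedge\RR^n$;
\item $\alpha\in\mu gH^\sharp$;
\item $\alpha\notin\CO K^\sharp$ for every u-subgroup $K\subsetneq H$.
\end{enumerate}
By Fact~\ref{ugroups}(3) they are first order in the pair, uniformly in $g$ and $H$. In $\CH$, by Fact~\ref{hull}, Lemma~\ref{smallest} and definable choice, they say that $\alpha$ is a non-contracting curve with $A_\alpha=gH$. So $\CA(X)$ is definable, by Fact~\ref{pairs}.

Members of $\CA(X)$ satisfy $(*)$ by Fact~\ref{hull}(2). Conversely, assume $(*)$. By saturation there is $\alpha\in X^\sharp$ in $\fR$ which satisfies (ii), and such that $\alpha v$ is infinite for every real vector $v$ not fixed by $H$. If $v$ is fixed by $H$, then $\alpha v$ is infinitesimally close to $gv$. This gives (i). Taking $v=v_K$ gives (iii). By Fact~\ref{pairs}, an element satisfying (i)--(iii) also exists in $\CH$.
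\end{proof}

\begin{lem}\label{poly}
If $X$ is the image of a polynomial map $P:\RR^d\to G$, then some member of $\CA(X)$ contains $X$. Moreover, $cK\in\CA(cK)$ for every coset $cK$ of a u-subgroup.
\end{lem}
\begin{proof}
We may assume $P(0)=e$. For $y\in\RR^d$ the curve $\gamma(t)=P(ty)$ is non-contracting. Write $H_y$ for $H_\gamma$. The polynomial $\gamma(t)v_{H_y}$ is bounded, hence constant, so $\gamma$ lies in $H_y$. Therefore the u-subgroup $H$ generated by all the $H_y$ contains $X$. If $v$ is not fixed by $H$, then $y\mapsto P(y)v$ is not constant, so $\|P(ty)v\|\to\infty$ for all $y$ outside a proper algebraic subset. Hence $H$ satisfies $(*)$.

For the second statement take $P(y)=u_1(y_1)\cdots u_d(y_d)$, where $u_1,\dots,u_d$ are unipotent one-parameter subgroups generating $K$. Then $H=K$.
\end{proof}

\section{The growth of definable curves}\label{sec-growth}

\subsection{A lower bound}
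The first lemma uses the classical device of dividing by one function and differentiating.

\begin{lem}\label{lower}
Let $f_0\prec\dots\prec f_d$ be positive germs in $\CH$. Let $\kappa=2$, or else let $\kappa=1$ and assume that all $f_{j+1}/f_j$ eventually exceed $t^\eps$ for some $\eps>0$. Then there is $\eta>0$ with the following property. For all large $a$, all $0<\ell\le3a$ and all $f=\sum c_jf_j$, there is an interval $J\subseteq[a,a+\ell]$ of length at least $\eta\ell$ on which
\[\frac{|f|}{f_0}\ge\eta\Bigl(\frac{\ell}{a^\kappa}\Bigr)^d\max_j|c_j|\frac{f_j(a)}{f_0(a)}.\]
In particular,
\begin{equation}\label{lowerbound}
\max_{[a,a+\ell]}|f|\ge\eta\,(\ell/a^\kappa)^d\,\bigl(\min_{[a,a+\ell]}f_0\bigr)\max_j|c_j|.
\end{equation}
\end{lem}
\begin{proof}
We use induction on $d$, the case $d=0$ being clear. We may assume $f_0=1$. Implied constants depend only on the $f_j$.

For $j\ge1$ the germ $f_j$ increases to infinity and $f_j'/f_j\gg t^{-\kappa}$. Indeed, $\log f_j$ is unbounded, and it exceeds $\eps\log t$ if $\kappa=1$. Since $f_{j+1}/f_j$ increases, $f_{j+1}'/f_j'\ge f_{j+1}/f_j$. So the induction hypothesis applies to $f_1',\dots,f_d'$. Also $t^3f_1'$ tends to infinity, hence is increasing, so $f_1'(t)\ge f_1'(a')/64$ for $a'\le t\le4a'$ and large $a'$.

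Put $m(t)=\max_{j\ge1}|c_j|f_j(t)$, $B=\max(|c_0|,m(a))$ and $a'=a+\ell/2$. If $m(a')\le|c_0|/2d$, then $|f|\ge B/2$ on $[a,a']$ and we are done. Otherwise $m(a')\ge B/2d$. By induction there is an interval $J'\subseteq[a',a+\ell]$ of length $\gg\ell$ on which
\[|f'|\gg(\ell/a^\kappa)^{d-1}\max_{j\ge1}|c_j|f_j'(a')\gg(\ell/a^\kappa)^{d-1}a^{-\kappa}B.\]
So $f$ is monotone on $J'$, and $|f|\gg(\ell/a^\kappa)^dB$ on the first or the last quarter of $J'$.
\end{proof}

\begin{prop}\label{reparam}
Theorem~\ref{equi}(2) holds.
\end{prop}
\begin{proof}
Let $\Bbbk\subseteq\CH$ be the field generated over $\RR$ by the entries of $\gamma$. Suppose first that every element of $\Bbbk$ tending to $+\infty$ eventually exceeds a positive power of $t$. This is automatic if $\Rom$ is polynomially bounded, as one sees by taking inverse functions.

Write the matrix of $\gamma(t)$ in a representation as $\Psi=\sum f_jA_j$, with positive $f_0\prec\dots\prec f_d$ in $\Bbbk$ and constant matrices $A_j$. Let $\Psi_+$ be the sum of the terms with $f_j\not\to0$. Then $\Psi-\Psi_+\to0$. As $\gamma$ is non-contracting, the matrices $A_j$ in $\Psi_+$ have no common kernel. Applying \eqref{lowerbound}, with $\kappa=1$, to the coordinates of $\Psi_+v$ gives $\max_{[T,2T]}\|\Psi_+v\|\gg\|v\|$. Hence \eqref{unc} holds.

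If our supposition fails, $\Bbbk$ contains unbounded germs. We claim that there is $w\in\Bbbk$ tending to $+\infty$ such that every element of $\Bbbk$ tending to $+\infty$ exceeds a positive power of $w$. Otherwise there are $w_1,w_2,\ldots\in\Bbbk$ tending to $+\infty$ with $\log w_{k+1}=o(\log w_k)$. Distinct monomials in these have distinct orders of growth. So the $w_k$ are algebraically independent, although $\Bbbk$ is finitely generated. This proves the claim. Now take $\theta$ with germ inverse to $w$, and apply the first case to $\gamma\circ\theta$.
\end{proof}

\subsection{A one-sided estimate}
Fix intervals $I_i=[a_i,a_i+\ell_i]$ with $a_i\to\infty$ and $0<\ell_i\le3a_i$. Put $Q_i=a_i+1/\ell_i$, and $f^{[i]}(s)=f(a_i+s\ell_i)$ for $s\in[0,1]$. We call $f$ \emph{negligible} if for every $N$ we have $\max_{I_i}|f|\le Q_i^{-N}$ for all large $i$.

\begin{lem}\label{tri}
Let $f\in\CH$ be positive and let $\omega_i=(\log f^{[i]})'$. After passing to a subsequence, one of the following holds:
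\begin{enumerate}[(a)]
\item $f$ is negligible;
\item $\omega_i$ converges uniformly on $[0,1]$ to an analytic function;
\item $\omega_i\to+\infty$ uniformly on $[0,1]$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\lambda=f'/f$, so that $\omega_i=\ell_i\lambda^{[i]}$. We may assume $\ell_i/a_i\to\vartheta$. If $t\lambda(t)$ has a finite limit $c$, then $\omega_i(s)\to c\vartheta/(1+\vartheta s)$ uniformly.

Otherwise $1/\lambda\prec t$, so $(1/\omega_i)'=((1/\lambda)')^{[i]}\to0$ uniformly. Along a subsequence, $\omega_i$ therefore converges uniformly to a constant in $[-\infty,\infty]$. It remains to treat the constant $-\infty$. In that case $t\lambda(t)\to-\infty$, so $u=-\log f$ satisfies $u/\log t\to+\infty$. Since $(1/u)'\to0$, for large $i$ we have $1/\ell_i\le u'(a_i)\le u(a_i)^2$. Thus $\log Q_i=o(u(a_i))$. As $f$ is decreasing, it is negligible.
\end{proof}

Call a sequence of continuous functions $\phi_i$ on $[0,1]$ \emph{weakly bounded} if $\sup_i\min_J|\phi_i|<\infty$ for every closed interval $J\subseteq[0,1]$ of positive length.

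\begin{lem}\label{normal}
Let $f_0,\dots,f_d\in\CH$ and $\phi_i=\sum_jc_{ij}f_j^{[i]}$, where $|c_{ij}|\le Q_i^N$ for a fixed $N$. If $(\phi_i)$ is weakly bounded, then a subsequence converges uniformly on compact subsets of $[0,1)$ to a function which is analytic on $(0,1)$.
\end{lem}
\begin{proof}
We use induction on the number of terms, starting from the empty sum. We may assume $f_0>0$, and we apply Lemma~\ref{tri} to $f_0$. Put $\lambda=f_0'/f_0$ and $E_i=f_0^{[i]}/f_0(a_i)$.

In case (a) the first term tends to zero uniformly, and can be dropped.

In case (b), $E_i$ converges uniformly to a positive analytic function. Let
\[\psi_i=\phi_i'-\omega_i\phi_i=\sum_{j\ge1}c_{ij}\ell_i\,(f_j'-\lambda f_j)^{[i]}.\]
Then $(\phi_i/E_i)'=\psi_i/E_i$. Given $J$, apply the mean value theorem between points in the first and last thirds of $J$ at which $\phi_i$ is bounded. This shows that $(\psi_i)$ is weakly bounded. As $\ell_i\le3Q_i$, the induction hypothesis applies to $\psi_i$. We conclude by integrating $\psi_i/E_i$ from points of $[0,1/2]$ at which $\phi_i$ is bounded.

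In case (c) let
\[\psi_i=\phi_i-\phi_i'/\omega_i=\sum_{j\ge1}c_{ij}\,(f_j-f_j'/\lambda)^{[i]}.\]
This is the quotient of the derivatives of $\phi_i/E_i$ and $1/E_i$. By Cauchy's mean value theorem, for $s<s'$ there is $s''\in(s,s')$ such that
\begin{equation}\label{cauchy}
\phi_i(s)=(1-q)\psi_i(s'')+q\,\phi_i(s'),\qquad q=E_i(s)/E_i(s')\in(0,1).
\end{equation}
If $s'-s$ is bounded below then $q\to0$. So $(\psi_i)$ is weakly bounded, as before. By induction we may assume that $\psi_i\to\psi$ uniformly on compact subsets of $[0,1)$, with $\psi$ analytic on $(0,1)$.

Given $\delta>0$, take $s'\in[1-\delta,1-\delta/2]$ with $\phi_i(s')$ bounded. Then \eqref{cauchy} shows that $\phi_i$ is uniformly bounded on $[0,1-\delta]$. Now apply \eqref{cauchy} with $s'=s+\delta'$, for small fixed $\delta'$. Since $\psi$ is continuous, we get $\phi_i\to\psi$ uniformly on compact subsets of $[0,1)$.
\end{proof}

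\begin{prop}\label{onesided}
Let $\Psi(t)\in\GL(V)$ be definable, with $\Psi(t)v\not\to0$ for all $v\ne0$. Let $P$ be a linear map defined on $V$ and let $\eps,r>0$. Then there are $\delta,T_0>0$ with the following property. If $T_0\le a<b\le4a$, and $v\in V$ satisfies $\|\Psi(t)v\|\le1$ on $[a,b]$ and $\|P\Psi(a)v\|\ge r$, then
\[\bigl|\{t\in[a,b]:\|P\Psi(t)v\|\le\delta\}\bigr|\le\eps(b-a).\]
\end{prop}
\begin{proof}
Otherwise there are counterexamples $I_i$, $v_i$ with $\delta=1/i$ and $a_i\to\infty$. Write $\Psi=\sum f_jA_j$ with positive $f_0\prec\dots\prec f_d$.

We first bound $v_i$. Pass to a subsequence on which Lemma~\ref{tri} applies to each $f_j$, and each $\log f_j(a_i)/\log Q_i$ converges in $[-\infty,\infty]$. If this limit is $-\infty$, then $f_j$ decreases to $0$ and is negligible. Otherwise $f_j$ falls under (b) or (c), and then $\min_{I_i}f_j\ge Q_i^{-N}$ for some $N$ and all large $i$.

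Let $\Psi_+$ be the sum of the terms of the second kind. Since $\Psi-\Psi_+\to0$, the matrices $A_j$ in $\Psi_+$ have no common kernel. We have $\ell_i/a_i^2\ge Q_i^{-3}$, so \eqref{lowerbound} with $\kappa=2$ gives
\[\max_{I_i}\|\Psi_+v_i\|\ge Q_i^{-N'}\|v_i\|\]
for some $N'$ and all large $i$. The entries of $\Psi-\Psi_+$ are negligible, and $\|\Psi v_i\|\le1$ on $I_i$. Hence $\|v_i\|\le2Q_i^{N'}$ for large $i$.

Lemma~\ref{normal} now applies to the coordinates of $\Psi^{[i]}v_i$. A subsequence converges on $[0,1)$ to a continuous function $\phi$, analytic on $(0,1)$, with $\|P\phi(0)\|\ge r$. So $P\phi$ has only countably many zeros. But each of the sets $\{s:\|P\Psi^{[i]}(s)v_i\|\le1/i\}$ has measure greater than $\eps$, and $P\phi$ vanishes at every point of $[0,1)$ that belongs to infinitely many of them. Such points form a set of measure at least $\eps$, a contradiction.
\end{proof}

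\section{The main result for curves}

\begin{thm}\label{curves}
Let $H$ be a u-subgroup and $h$ a definable curve on $H$. Suppose that in every representation of $H$ the curve $h$ satisfies \eqref{unc}, and $\|h(t)v\|\to\infty$ unless $v$ is fixed by $H$. Then for every point $x$ of every homogeneous $H$-space,
\[\nu_T:=\frac1T\int_T^{2T}\delta_{h(t)x}\,dt\longrightarrow\mu_{H,x}\qquad(T\to\infty).\]
\end{thm}

By Theorem~\ref{ratner}, we may replace $\CG$ by a closed subgroup and assume that $\CG$ is connected, $x=e\Gamma$, and $Hx$ is dense in $M=\CG/\Gamma$. We use induction on $\dim\CG$, and assume $\dim\CG>0$. Let $\pi:\CG\to M$ be the quotient map. The group $H$ acts on $\bigwedge\Lie(\CG)$, and on the corresponding space for each quotient of $\CG$, by a representation. Proposition~\ref{onesided} applies to $h$ in all of these.

\subsection{No escape of mass}
The following lemma is a variant of the induction over posets in \cite{KM}. It asks for an estimate only on the intervals of a given family, and not on their subintervals.

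\begin{lem}\label{cover}
Let $\CJ$ be a finite indexed family of bounded open intervals, forming the vertices of a graph with no clique of more than $k$ vertices. For $J\in\CJ$ let $E_J\subseteq J$ have measure at most $\eps|J|$. Call $t$ \emph{bad} if every maximal clique of $\{J\in\CJ:t\in J\}$ has a member $J$ with $t\in E_J$. Then the bad points form a set of measure at most $12^k\eps\,|\bigcup\CJ|$.
\end{lem}
\begin{proof}
A point outside $\bigcup\CJ$ is not bad, because for it the empty clique is maximal. This settles $k=0$, and we proceed by induction.

Choose $J_1,\dots,J_N\in\CJ$ covering $\bigcup\CJ$, with $N$ minimal, ordered by their left endpoints. No point lies in three of them, so $\sum|J_i|\le2|\bigcup\CJ|$. No $J\in\CJ$ meets both $J_i$ and $J_j$ with $j\ge i+3$, since it could then replace $J_{i+1},\dots,J_{j-1}$.

Let $\CJ_i$ consist of the intervals that meet $J_i$ and are adjacent to it in the graph. Then $\bigcup\CJ_i\subseteq J_{i-2}\cup\dots\cup J_{i+2}$, so $\sum_i|\bigcup\CJ_i|\le10|\bigcup\CJ|$. The cliques of $\CJ_i$ have at most $k-1$ vertices. If $t\in J_i$, then adding $J_i$ to a maximal clique of $\{J\in\CJ_i:t\in J\}$ gives a maximal clique of $\{J\in\CJ:t\in J\}$. So a bad point of $J_i$ either lies in $E_{J_i}$ or is bad for $\CJ_i$. The bad set therefore has measure at most $(2+10\cdot12^{k-1})\eps|\bigcup\CJ|$.
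\end{proof}

\begin{prop}\label{tight}
Every weak-$*$ limit of $\nu_T$, as $T\to\infty$, is a probability measure.
\end{prop}
\begin{proof}
It is enough to work in one factor $\CG_i/\Gamma_i$ of Fact~\ref{cusps}. In case (R), regard $\Sigma$, modulo sign, as a graph with no edges. In case (A), put $r_0=1$ and let $\Sigma$ consist of the wedges of bases of the nonzero proper primitive subgroups of $\Lambda$. Join two of these if one subgroup strictly contains the other. In both cases cliques have at most $k$ vertices, for some $k$, and the following holds for $0<\delta<r\le r_0$.
\begin{quote}
The points $g\Gamma_i$ for which some maximal clique of $\{v\in\Sigma:\|gv\|<r\}$ consists of vectors with $\|gv\|\ge\delta$ lie in a compact set.
\end{quote}
In case (R) this is immediate. In case (A) the clique gives a flag $0=\Delta_0\subset\dots\subset\Delta_{l+1}=\Lambda$. Let $z\in\Delta_{j+1}\setminus\Delta_j$, and let $\Delta$ be the primitive hull of $\Delta_j+\ZZ z$. Either $\Delta=\Delta_{j+1}$, or $\Delta$ is adjacent to every member of the clique. In both cases $g\Delta$ has covolume at least $\delta$. As $g\Delta_j$ has covolume at most $1$, we get $\|gz\|\ge\delta$, and Mahler's criterion applies.

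By \eqref{unc} there is $r\le r_0$ such that $\max_{[T/2,T]}\|h(t)v\|>r$ for all $v\in\Sigma$ and all large $T$. Let $\CJ$ consist of the components of the sets
\[\{t\in(T/2,2T):\|h(t)v\|<r\},\qquad v\in\Sigma\text{ modulo sign},\]
that meet $(T,2T)$, with the adjacency inherited from $\Sigma$. This family is finite, by discreteness and o-minimality. Each member $J=(a,b)$ has $\|h(a)v\|=r$ and $b\le4a$.

Given $\eps>0$, Proposition~\ref{onesided} provides $0<\delta<r$ such that $E_J=\{t\in J:\|h(t)v\|<\delta\}$ has measure at most $\eps|J|$, for all $J\in\CJ$ and all large $T$. By Lemma~\ref{cover}, the image of $h(t)x$ lies in a compact set independent of $T$, for all $t\in(T,2T)$ outside a set of measure at most $2\cdot12^k\eps T$.
\end{proof}

From now on $\nu$ is such a limit.

\subsection{Unipotent invariance}
The group found in the next proposition is the Peterzil--Steinhorn subgroup of the curve \cite{PSt}, which is also used in \cite{PS,BSX}.

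\begin{prop}\label{invariance}
The measure $\nu$ is invariant under a nontrivial $\Ad$-unipotent one-parameter subgroup $W=\exp(\RR\xi)$ of $\CG$.
\end{prop}
\begin{proof}
For large $t$ let $B(t)=d\rho(h'(t)h(t)^{-1})$ and $\sigma(t)=\|B(t)\|$. We first show that $t\sigma(t)\to\infty$.

There is a nontrivial representation $\tau$ of $H$ with $\ker d\rho\subseteq\ker d\tau$. Indeed, take $\tau=\Ad\circ\rho$ if this is nontrivial. If it is trivial, then $\ker d\rho$ is a proper ideal containing the derived algebra of $\Lie(H)$. By Fact~\ref{ugroups}, $H/[H,H]$ is a vector group, so a nonzero linear form vanishing on $\ker d\rho$ integrates to a polynomial homomorphism $H\to\RR$. This gives a unipotent representation of dimension two.

If $\sigma=O(1/t)$, then Gronwall's inequality gives $\|\tau(h(t))v\|\ll\|\tau(h(T))v\|$ for $t\in[T,2T]$. By \eqref{unc}, $\tau(h(T))^{-1}$ is bounded. It has determinant $1$, so $\tau(h(T))$ is bounded too. Then $H$ fixes every vector, a contradiction.

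Let $\xi=\lim B/\sigma$. For $f\in C_c^\infty(M)$, let $\xi f$ be the derivative of $f$ along $\xi$. Then
\[\nu_T(\xi f)=\frac1T\int_T^{2T}\frac1{\sigma(t)}\,\frac{d}{dt}f(h(t)x)\,dt+o(1).\]
Since $1/\sigma$ is monotone and is $o(t)$, integration by parts shows that the right side tends to $0$. So $\nu$ is invariant under $\exp(\RR\xi)$.

It remains to see that $\ad\xi$ is nilpotent. Let $\Psi=\Ad\circ\rho\circ h$, so that $\Psi'=(\ad B)\Psi$. Since $(1/\sigma)'\to0$, we have $\sigma(a+s/\sigma(a))/\sigma(a)\to1$, and therefore
\[\Psi(a+s/\sigma(a))\,\Psi(a)^{-1}\to\exp(s\ad\xi)\qquad(a\to\infty),\]
uniformly for bounded $s\ge0$. By o-minimality, the matrix coefficients $\langle\Psi(t)v,v'\rangle$ have a uniformly bounded number of sign changes. The same then holds for $\exp(s\ad\xi)$, so all eigenvalues of $\ad\xi$ are real.

Suppose that $w$ is a unit eigenvector with a negative eigenvalue. Take $v=\Psi(a)^{-1}w/2$ and $b=a+R/\sigma(a)$. For large $R$, and then large $a$, this contradicts Proposition~\ref{onesided} with $P$ the identity and $\eps=r=1/2$. So there is no negative eigenvalue. Finally $\det\Psi=1$, so $\ad\xi$ has trace $0$, and all its eigenvalues vanish.
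\end{proof}

\subsection{The singular sets}
Apply Fact~\ref{singular} to $W$. For each of the countably many groups $F$ that occur, let $N_F=\{g:F(g)=F\}$. This is a Borel set, being obtained from the closed set $\{g:g^{-1}Wg\subseteq F\}$ by removing countably many closed sets of the same form.

\begin{prop}\label{linear}
If $\nu(\pi(N_F))>0$, then $F$ is normal in $\CG$.
\end{prop}
\begin{proof}
Write $p=p_F$. Suppose first that $H$ fixes some $v\in\Gamma p$. The closed set $\{g:g^{-1}v\in\Gamma p\}$ contains the dense set $\rho(H)\Gamma$, so it is all of $\CG$. As $\CG$ is connected and $\Gamma p$ is discrete, $\CG$ fixes $v$. So $v=p$ and $F$ is normal.

Assume now that $H$ fixes no element of $\Gamma p$. We show that $\nu(\pi(C))=0$ for every compact $C\subseteq N_F$, which completes the proof.

We have $\xi\wedge gp=0$ if and only if $g^{-1}Wg\subseteq F$. Let $g\in N_F$ and $\lambda\in\Gamma$ satisfy $\xi\wedge g\lambda p=0$. Then $g^{-1}Wg\subseteq\lambda F\lambda^{-1}$, so $F=\lambda F\lambda^{-1}$ by minimality of $F(g)$. Thus $\lambda p$ is a multiple of $p$. As $\Gamma p$ is closed and omits $0$, we get $\lambda p=\pm p$.

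Fix $\eps>0$. Let $\delta_1<1$ be given by Proposition~\ref{onesided} for the identity map and $r=1$. Choose $R$ with $\|gp\|<\delta_1R$ on $C$. For $g$ in a compact neighborhood of $C$, only finitely many $v\in\Gamma p$ can satisfy $\|gv\|<R$. By the previous paragraph, there are therefore an open set $\Omega_0\supseteq C$ and $r>0$ such that, with
\[\Phi=\{w:\|w\|<R,\ \|\xi\wedge w\|<r\},\]
the conditions $g\in\Omega_0$, $v\in\Gamma p$ and $gv\in\Phi$ imply $v=\pm p$. Let $\delta_2<r/R$ be given by Proposition~\ref{onesided} for the map $w\mapsto\xi\wedge w$ and the constant $r/R$. Put
\[\Phi'=\{w:\|w\|<\delta_1R,\ \|\xi\wedge w\|<\delta_2R\},\qquad\Omega=\{g\in\Omega_0:gp\in\Phi'\}.\]
Then $\Phi'\subseteq\Phi$, and $\Omega$ is an open set containing $C$.

For large $T$, no $v\in\Gamma p$ has $\|h(t)v\|\le R$ throughout $[T/2,T]$. Indeed, \eqref{unc} confines such $v$ to a fixed finite set, and $\|h(t)v\|\to\infty$ for each member of that set.

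Let $E=\{t\in(T,2T):h(t)x\in\pi(\Omega)\}$. For $t\in E$ there is $v_t\in\Gamma p$ with $h(t)v_t\in\Phi'$, and up to sign it is the only $v\in\Gamma p$ with $h(t)v\in\Phi$. Let $J_t=(a,b)$ be the component of $\{s\in(T/2,2T):h(s)v_t\in\Phi\}$ containing $t$. By the previous paragraph $a>T/2$, so either $\|h(a)v_t\|=R$ or $\|\xi\wedge h(a)v_t\|=r$.

If $s\in E\cap J_t$ then $v_s=\pm v_t$, so $h(s)v_t\in\Phi'$. Proposition~\ref{onesided}, applied to $v_t/R$, thus gives $|E\cap J_t|\le\eps|J_t|$ for large $T$. The intervals $J_t$ are finite in number, and a minimal subcover of $E$ has multiplicity at most two. Hence $|E|\le3\eps T$. Since $\pi(\Omega)$ is open, $\nu(\pi(C))\le\nu(\pi(\Omega))\le3\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{curves}]
The sets $\pi(N_F)$ cover $M$, and those of positive measure come from normal subgroups. If $F$ is one of these, then $g^{-1}Wg\subseteq F$ for all $g$, so $F(g)\subseteq F$ for all $g$. There is therefore only one such group $F$, and $\nu(\pi(N_F))=1$.

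For $f\in C_c(M)$, let $\bar f(y)$ be the average of $f$ over the closed orbit $Fy$. This is a bounded continuous function on the homogeneous $H$-space $\CG/F\Gamma$. By $W$-invariance, Fact~\ref{singular}(1) and dominated convergence, $\nu(f)=\nu(\bar f)$. Since $\dim\CG/F<\dim\CG$, the induction hypothesis says that the image of $\nu$ in $\CG/F\Gamma$ is the invariant probability measure. So $\nu(f)$ is the integral of $f$ for the invariant probability measure on $M$. This holds for every limit $\nu$.
\end{proof}

\begin{cor}\label{dense}
Let $\gamma$ be a non-contracting definable curve on $G$, with $A_\gamma=gH$, and let $x$ be a point of a homogeneous $G$-space. If $\gamma$ is uniformly non-contracting, then $\frac1T\int_0^T\delta_{\gamma(t)x}\,dt\to g\mu_{H,x}$. In all cases, $g\cl(Hx)$ is contained in the closure of $\{\gamma(t)x:t\ge0\}$.
\end{cor}
\begin{proof}
Suppose that $\gamma$ is uniformly non-contracting, and take $h$ as in Fact~\ref{hull}. By Lemma~\ref{extend} it satisfies the hypotheses of Theorem~\ref{curves}. The average of $\delta_{h(t)x}$ over $[0,T]$ is $\sum_{k\ge1}2^{-k}\nu_{T/2^k}$, so it tends to $\mu_{H,x}$. As $\gamma(t)h(t)^{-1}\to g$, the first statement follows. For the second, use Proposition~\ref{reparam}, noting that $A_{\gamma\circ\theta}=A_\gamma$.
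\end{proof}

\section{Neat families of cosets}

We fix a definable $X\subseteq G$, and write $\widehat X$ for the union of the members of $\CA(X)$. The first half of the next proof is the partition into neat families of \cite{PS}.

\begin{prop}\label{finite}
There is a finite set $\mathcal L$ of u-subgroups such that every member of $\CA(X)$ is contained in a member $cL$ of $\CA(X)$ with $L\in\mathcal L$.
\end{prop}
\begin{proof}
By Proposition~\ref{criterion} and definable choice, $\CA(X)=\{g_tH_t:t\in T\}$, with $T$, $g_t$ and $H_t$ definable. We find such a set $\mathcal L$ for every definable subfamily, by induction on $\dim T$.

For $t\in T$, the group generated by the $H_s$, with $s$ in a neighborhood of $t$ in $T$, is a u-subgroup. For dimension reasons it is the same group $L_t$ for all small neighborhoods. By Fact~\ref{ugroups}(3), it depends definably on $t$. After removing a subset of smaller dimension, $T$ is a finite union of connected definable manifolds, open in $T$, on which $g_t$ is continuous and $\dim L_t$ is constant.

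Let $T'$ be one of them. Since $L_s\subseteq L_t$ for $s$ close to $t$, the group $L_t$ is locally constant on $T'$, hence equal to a fixed group $L$. Thus the family over $T'$ is \emph{neat}: the groups $H_t$, for $t$ in any nonempty open subset, generate $L$.

We claim that $g_{t_0}L\in\CA(X)$ for every $t_0\in T'$, and we verify $(*)$. Let $U$ be an open neighborhood of $g_{t_0}$, let $R>0$, and let $v_1,\dots,v_k$ be vectors not fixed by $L$. Each set $\{t\in T':H_t\text{ fixes }v_j\}$ is definable with empty interior, hence nowhere dense. So there is $t\in T'$ such that $g_t\in U$ and $H_t$ fixes none of the $v_j$. By $(*)$ for $g_tH_t$, there is $a\in X\cap UH_t\subseteq X\cap UL$ with $\|av_j\|>R$ for all $j$.
\end{proof}

\begin{lem}\label{absorb}
Every coset $cK$ of a u-subgroup that is contained in $\widehat X$ is contained in a member of $\CA(X)$.
\end{lem}
\begin{proof}
By Lemma~\ref{poly} there is a non-contracting definable curve $\beta$ on $cK$ with $A_\beta=cK$. By Proposition~\ref{finite} and o-minimality, there is $L\in\mathcal L$ such that $\beta(s)L\in\CA(X)$ for all large $s$. Let $K'$ be generated by $K$ and $L$. We verify $(*)$ for $cK'$.

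Let $U$ be an open neighborhood of $c$, let $R>0$, and let $v_1,\dots,v_k$ be vectors not fixed by $K'$. Those $v_j$ that are fixed by $L$ are not fixed by $K$. So for large $s$ there is a neighborhood $U'\subseteq UK'$ of $\beta(s)$ such that $\|bv_j\|>R$ for all $b\in U'$ and all these $v_j$. Apply $(*)$ to $\beta(s)L$, $U'$ and the remaining vectors. We get $a\in X\cap U'L\subseteq X\cap UK'$ with $\|av_j\|>R$ for every $j$.
\end{proof}

\section{The main theorem}

\subsection{The closure formula}
Let $L_1,\dots,L_m$ be the distinct nontrivial groups in $\mathcal L$ that have a coset in $\CA(X)$. Put $L_0=\{e\}$ and $C_0=\cl(X)$. By curve selection, the singletons in $\CA(X)$ are the points of $C_0$.

For $0\le i\le m$, choose definably an element $z_i(a)$ of minimal norm in each coset $aL_i$. If a definable curve $\gamma$ is near $cL_i$, then $z_i(\gamma(t))$ is bounded and converges to a point of $cL_i$. For $i\ge1$ let
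\[Z_i=\bigl\{z:(z,0)\in\cl\{(z_i(a),1/\|a\|):a\in X\}\bigr\},\qquad C_i=\{c\in Z_i:cL_i\in\CA(X)\}.\]
The set $C_i$ is definable, and it is closed by the criterion $(*)$. As in \cite{PS}, $Z_i\times\{0\}$ lies in the frontier of a definable image of $X$, so $\dim C_i<\dim X$. By continuity, every element of $Z_i$ has minimal norm in its coset of $L_i$.

If $A_\gamma=cL_i$ with $i\ge1$, then $\gamma$ is unbounded, so $\lim z_i(\gamma(t))\in cL_i\cap C_i$. With Proposition~\ref{finite}, this shows that every member of $\CA(X)$ lies in a coset $cL_i$ with $0\le i\le m$ and $c\in C_i$. Hence
\begin{equation}\label{hat}
\widehat X=\bigcup_{i=0}^mC_iL_i.
\end{equation}
Corollary~\ref{dense} gives the inclusion $\supseteq$ in \eqref{formula}.

\begin{proof}[Proof that (a) implies (b) and the compactness statement]
Let $(a_k)$ be any sequence in $X$. Passing to a subsequence, assume that each $z_i(a_k)$, $0\le i\le m$, converges to a point $\zeta_i$ in the one-point compactification of $G$. This compactification is semialgebraic, so curve selection gives a definable curve $\gamma$ on $X$ with $z_i(\gamma(t))\to\zeta_i$ for all $i$. By (a), $\gamma$ is near $cL_i$ for some $i$ and some $c\in C_i$. For this $i$ we have $\zeta_i\in cL_i$.

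Suppose that $a_kx\to y$. Then $z_i(a_k)^{-1}a_kx$ lies in $L_ix$ and tends to $\zeta_i^{-1}y$. So $y\in\zeta_i\cl(L_ix)=c\cl(L_ix)$. This proves \eqref{formula}.

The first paragraph also shows that $\min_i\|z_i(a)\|$ is bounded on $X$, say by $R$. Let $L_i$ be maximal, let $c\in C_i$, and write $cL_i=A_\gamma$ with $\gamma$ on $X$. For some $j$ we have $\|z_j(\gamma(t))\|\le R$ for all large $t$. By Lemma~\ref{smallest}, $L_i\subseteq L_j$, so $j=i$. Thus $cL_i$ contains an element of norm at most $R$, and therefore $\|c\|\le R$.
\end{proof}

Clearly (b) implies (c). For the converse we need a supply of homogeneous spaces.

\subsection{Two kinds of test spaces}
Let $W$ be a Euclidean space of dimension $d\ge2$. A \emph{grid} is a translate of a unimodular lattice in $W$. The grids form a quotient $M_W$ of $\SL(W)\ltimes W$ by a lattice. If $W$ is a representation of $\SL(n,\RR)$, then $M_W$ is a homogeneous $G$-space.

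For $v\in W$ let $Y(v)$ be the closed set of grids containing $v$, and put $Y(\infty)=M_W$. We have $gY(v)=Y(gv)$ for $g\in\SL(W)$. If $V$ is a proper subspace of $W$, then a generic lattice meets $V$ only in $0$. So for each $v\in V$ some grid meets $V$ exactly in $\{v\}$, and some grid misses $V$ altogether.

\begin{lem}\label{mixing}
Let $g_k\to\infty$ in $\SL(W)$, and let $g_kv\to w\in W\cup\{\infty\}$. Let $O$ be a nonempty relatively open subset of $Y(v)$, and $O'$ an open subset of $M_W$ meeting $Y(w)$. Then $g_kO$ meets $O'$ for all large $k$.
\end{lem}
\begin{proof}
Every subsequence satisfies the same hypotheses, so we may pass to subsequences. Fix $v+\Lambda\in O$. By the Howe--Moore mixing theorem \cite{HM}, for any unimodular lattice $\Lambda'$ there are lattices $\Lambda_k\to\Lambda$ with $g_k\Lambda_k\to\Lambda'$. If $w$ is finite, it suffices to take $w+\Lambda'\in O'$.

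Let $w=\infty$. Choose a unit vector $\eta_k$ with $\|g_k^{-1}\eta_k\|=\|g_k\|^{-1}$, in the operator norm. Choose a linear form $l_k$ with $l_k(g_kv)=1$ and $\|l_k\|=\|g_kv\|^{-1}$. Define a traceless operator by
\[N_ku=l_k(u)\eta_k-\tfrac1d\,l_k(\eta_k)u.\]
Both $N_k$ and $g_k^{-1}N_kg_k$ have norm at most $2\|l_k\|$, which tends to $0$. Also $1/2\le\|N_kg_kv\|\le3/2$, so we may assume that $N_kg_kv\to\zeta\ne0$.

Choose $\Lambda'$ so that $O'$ contains a translate of $\Lambda'$ and $\RR\zeta+\Lambda'$ is dense in $W$. The second condition holds for almost all $\Lambda'$. With $\Lambda_k$ as above, we may assume that $g_kv+g_k\Lambda_k\to w'+\Lambda'$. Choose $s\in\RR$ with $w'-s\zeta+\Lambda'\in O'$, and let $u_k=\exp(sN_k)$. The grids $v+g_k^{-1}u_kg_k\Lambda_k$ tend to $v+\Lambda$, so they eventually lie in $O$. Their images under $g_k$ are $u_k(u_k^{-1}g_kv+g_k\Lambda_k)$. Since $u_k\to e$ and $u_k^{-1}g_kv-g_kv\to-s\zeta$, these images tend to $w'-s\zeta+\Lambda'$.
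\end{proof}

Vectors cannot distinguish $H$ from $\bar H$. For this we use two arithmetic results. By Morris \cite{Mo}, every real semisimple Lie algebra has a $\QQ$-form over which all of its finite dimensional real representations can be realized by rational matrices. By \cite[2.0.14]{De}, if $\mathbf S$ is a connected semisimple $\QQ$-group, then every sufficiently small congruence subgroup of $\mathbf S(\QQ)$ lies in the identity component of $\mathbf S(\RR)$.

\begin{lem}\label{components}
For every u-subgroup $H$ there is a closed $H$-invariant subset $Y_H$ of a homogeneous $G$-space, carrying an $H$-invariant probability measure, such that $gY_H\cap Y_H=\emptyset$ for all $g\in\bar H\setminus H$.
\end{lem}
\begin{proof}
Write $H=S\ltimes U$. Define a flag $(V_j)$ in $\RR^n$ by taking $V_0=0$ and letting $V_j/V_{j-1}$ be the space of $U$-fixed vectors in $\RR^n/V_{j-1}$. Let $N\supseteq U$ be the group acting trivially on all $V_j/V_{j-1}$. Split the flag $S$-invariantly. By Morris' theorem we can choose bases of the summands in which $\bar S$ is defined over $\QQ$. In the resulting basis of $\RR^n$, the group $N$ is defined over $\QQ$ as well.

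Let $\Gamma$ be the principal congruence subgroup of level $q$ in this basis. The block diagonal part of an element of $\Gamma\cap\bar SN$ lies in $\Gamma\cap\bar S$. So for suitable $q$ we have $\Gamma\cap\bar SN\subseteq SN$. By \cite{BHC}, the orbit $Y_H=SN\Gamma/\Gamma$ is closed in $\SL(n,\RR)/\Gamma$ and has finite volume. If $g\in\bar H$ and $gY_H$ meets $Y_H$, then $g\in SN(\Gamma\cap\bar SN)SN=SN$. Hence $g\in SN\cap\bar SU=H$.
\end{proof}

\subsection{The converse}

\begin{prop}\label{sharp}
If $g\in G\setminus\widehat X$, then $gx\notin\cl(Xx)$ for some point $x$ of some homogeneous $G$-space.
\end{prop}
\begin{proof}
Let $\alpha\in X^\sharp$ in $\CH$. By Fact~\ref{hull}, either $\alpha v$ is infinitesimal for some nonzero real $v\in\bigwedge\RR^n$, or $\alpha\in\mu cL_i^\sharp$ for some $0\le i\le m$ and $c\in C_i$. By Fact~\ref{pairs}, the same is true of every $\alpha\in X^\sharp$ in $\fR$.

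For each such $\alpha$ we find a definable $D\subseteq G$ with $\alpha\in D^\sharp$, and a point $x$ of a homogeneous $G$-space, such that $gx\notin\cl(Dx)$. By saturation, finitely many of the sets $D$ cover $X$. The product of the corresponding spaces and points then proves the proposition.

Suppose that, for some real vector $v$ in a representation $V$ of $\SL(n,\RR)$, the vector $\alpha v$ is infinitesimally close to a real vector $w\ne gv$. Let $B\subseteq V$ be a closed ball about $w$ that omits $gv$, and let $D=\{a\in G:av\in B\}$. Let $x$ be a grid in $V\oplus\RR^n$ with $x\cap V=\{v\}$. Every grid in $\cl(Dx)$ meets $B$, while $gx\cap V=\{gv\}$.

This covers the first alternative. Taking $v=v_{L_i}$, it also covers the second when $g\notin c\bar L_i$. By \eqref{hat}, the remaining case is $g\in c\bar L_i\setminus cL_i$. Take $x\in Y_{L_i}$. Then $gx\notin cY_{L_i}$, so $gx$ lies outside the closed set $BY_{L_i}$ for some compact semialgebraic neighborhood $B$ of $c$. We take $D=BL_i$.
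\end{proof}

Together with \eqref{hat} and the inclusion $\supseteq$ in \eqref{formula}, this proves the last sentence of Theorem~\ref{main}.

\begin{prop}\label{detect}
Let $\gamma$ be an unbounded definable curve on $G$, and let $K_1,\dots,K_r$ be u-subgroups. There are points $x,y$ of a homogeneous $G$-space such that $y$ lies in the closure of $\{\gamma(t)x:t\ge0\}$, and such that for all $j$ and all $c\in G$,
\[y\in c\cl(K_jx)\ \Longrightarrow\ \gamma\text{ is near }cK_j.\]
\end{prop}
\begin{proof}
Let $v_j=v_{K_j}\in V_j$, let $W_j=V_j\oplus\RR^n$, and let $w_j=\lim\gamma(t)v_j\in V_j\cup\{\infty\}$. Choose a grid $y_j$ in $W_j$ such that $y_j\cap V_j$ is $\{w_j\}$ if $w_j$ is finite, and is empty otherwise. Put $y'=(y_1,\dots,y_r)$ and $Y'=\prod_jY(v_j)$.

Since $\gamma(t)\to\infty$ in each $\SL(W_j)$, Lemma~\ref{mixing} applies. It shows that for every open neighborhood $O'$ of $y'$ and every $k$, the points $x'\in Y'$ with $\gamma(t)x'\in O'$ for some $t\ge k$ form a dense open subset of $Y'$. By Baire's theorem there are $x'\in Y'$ and $t_k\to\infty$ with $\gamma(t_k)x'\to y'$.

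Let $I$ be the set of $j$ with $w_j\in Gv_j$. For $j\in I$, the curve $\gamma$ is near a coset $g_jK_j$ with $g_jv_j=w_j$. Write $\gamma(t_k)=b_{jk}h_{jk}$, where $b_{jk}\to g_j$ and $h_{jk}\in K_j$. The element $h_k=(h_{jk})_{j\in I}$ preserves the product probability measure on $Y''=\prod_{j\in I}Y_{K_j}$. Take a compact $Q\subseteq Y''$ of positive measure. The sets $h_k^{-1}Q$ all have this measure, so some point $x''$ lies in infinitely many of them. Along a subsequence, $\gamma(t_k)x''$ therefore converges to a point $y''\in\prod_{j\in I}g_jY_{K_j}$.

Let $x=(x',x'')$ and $y=(y',y'')$, and suppose that $y\in c\cl(K_jx)$. Then the grid $y_j$ contains $cv_j$, so $cv_j=w_j$. Thus $j\in I$ and $c\in g_j\bar K_j$. Moreover $cY_{K_j}$ meets $g_jY_{K_j}$, so $c\in g_jK_j$ by Lemma~\ref{components}.
\end{proof}

\begin{proof}[Proof that (c) implies (a)]
Let $\gamma$ be a definable curve on $X$. If it is bounded, it is near $A_\gamma$. Otherwise take $x$ and $y$ from Proposition~\ref{detect}. As $y\in\cl(Xx)$, condition (c) shows that $\gamma$ is near $cK_j$ for some $j$ and some $c\in E_j$. By (c) again, $cK_jx_0\subseteq\cl(Xx_0)$ for every point $x_0$ of every homogeneous $G$-space. So $cK_j\subseteq\widehat X$, by Proposition~\ref{sharp}. By Lemma~\ref{absorb}, $cK_j$ lies in a member of $\CA(X)$, and $\gamma$ is near that member. This completes the proof of Theorem~\ref{main}.
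\end{proof}

\begin{proof}[Proofs of Corollaries~\ref{cor1} and~\ref{cor2}]
In Corollary~\ref{cor1}, every definable curve $\gamma$ on $X$ is non-contracting, and so is near $A_\gamma\in\CA(X)$. Subsets of a unipotent subgroup satisfy the hypothesis because the orbits of a unipotent algebraic group in a representation are closed.

In Corollary~\ref{cor2}, the existence of the curve means that $G\in\CA(X)$. This implies the equality of closures, by Corollary~\ref{dense}. Conversely, that equality gives $\widehat X=G$ by Proposition~\ref{sharp}, and then $G\in\CA(X)$ by Lemma~\ref{absorb}.
\end{proof}

\section{On uniform distribution}

\begin{proof}[Proof of Theorem~\ref{equi}]
By Proposition~\ref{reparam} and Corollary~\ref{dense}, it only remains to show that uniform non-contraction is necessary in (1).

Suppose that \eqref{unc} fails in a representation $V$. By Lemma~\ref{extend} we may take $V$ to be a representation of $\SL(n,\RR)$, of dimension at least $2$. After rescaling, there are $T_k\to\infty$, $\eps_k\to0$ and $v_k\in V$ with $\|v_k\|\to\infty$ and $\|\gamma(t)v_k\|<\eps_k$ on $[T_k,2T_k]$. Let $O_k$ be the open set of unimodular lattices in $V$ that contain a nonzero vector $z$ with $\|\gamma(t)z\|<\eps_k$ on $[T_k,2T_k]$.

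Any lattice $\Lambda$ contains vectors at bounded distance from the $v_k$. As $\|v_k\|\to\infty$, there are $u_k\to e$ in $\SL(V)$ with $v_k\in u_k\Lambda$. So $\bigcup_{k\ge k_0}O_k$ is dense for every $k_0$, and by Baire's theorem some lattice $x$ lies in infinitely many $O_k$. For these $k$, by Mahler's criterion, $\{\gamma(t)x:T_k\le t\le2T_k\}$ eventually misses any given compact set. Every limit of the averages over $[0,2T_k]$, along these $k$, thus has mass at most $1/2$.
\end{proof}

\begin{sample}
Let $G=\SL(2,\RR)\times\SL(2,\RR)$ and $u(t)=\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$. The curve $\gamma(t)=(u(t),u(\log(1+t)))$ is definable in $\RR_{\exp}$ and non-contracting, and $A_\gamma$ is the group $H=u(\RR)\times u(\RR)$.

It is not uniformly non-contracting. In the standard representation of the second factor, the vector $v=(-\log(1+T),1)$ is long, while $\|\gamma(t)v\|\le2$ on $[T,2T]$. So the averages along $\gamma$ do not always converge to a probability measure.

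On the other hand, the entries of $\gamma(e^t-1)$ generate the field $\RR(t,e^t)$, to which the first case in the proof of Proposition~\ref{reparam} applies. Hence $\gamma(e^t-1)x$ is equidistributed in $\cl(Hx)$, for every point $x$ of every homogeneous $G$-space.
\end{sample}

\end{document}
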